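\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,a4}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{conjecture}{Conjecture}

\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\load}{\operatorname{load}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{\bf The exponent for spanning universality of random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study spanning subgraphs of bounded degree in the binomial random graph $G(n,p)$. We prove that, for every fixed $\Delta\geq2$, if $p\geq K(n^{-1}\log^5n)^{2/(\Delta+1)}$, then with high probability $G(n,p)$ contains all graphs on $n$ vertices with maximum degree at most $\Delta$ simultaneously. The exponent $2/(\Delta+1)$ is optimal, so this establishes a conjecture of Ferber, Kronenberg and Luh up to a power of $\log n$. The proof adapts a slice-by-slice union bound from percolation of words.
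\end{abstract}

\section{Introduction}\label{intro}

We study universality of the binomial random graph. Let $G(n,p)$ be the graph on $[n]=\{1,\dots,n\}$ in which each pair is an edge with probability $p$, independently of the other pairs. Given $\Delta\geq2$, let $\HH(n,\Delta)$ be the family of graphs on $n$ vertices with maximum degree at most $\Delta$. A graph is \textbf{universal} for a family if it contains a copy, not necessarily induced, of every member. An event holds \textbf{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$. Logarithms are natural unless a base is shown.

The family $\HH(n,\Delta)$ includes a graph made of $\lfloor n/(\Delta+1)\rfloor$ disjoint copies of $K_{\Delta+1}$ and at most $\Delta$ isolated vertices. The threshold for containing this graph is
\begin{equation}\label{pstar}
p^*(n,\Delta)=\big(n^{-1}\log^{1/\Delta}n\big)^{2/(\Delta+1)};
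\end{equation}
see Johansson, Kahn and Vu \cite{JKV}. Hence $G(n,p)$ is w.h.p.\ not universal for $\HH(n,\Delta)$ when $p=o(p^*)$.

\subsection{Background and motivation}

The universality question asks how large $p$ must be for $G(n,p)$ to be universal for $\HH(n,\Delta)$. It goes back to Alon, Capalbo, Kohayakawa, R\"odl, Ruci\'nski and Szemer\'edi \cite{ACKRRS}, who showed that $p\geq K(n^{-1}\log n)^{1/\Delta}$ suffices for graphs on $(1-\varepsilon)n$ vertices. Dellamonica, Kohayakawa, R\"odl and Ruci\'nski \cite{DKRR} obtained the same bound for spanning graphs when $\Delta\geq3$. At this density any $\Delta$ vertices have a common neighbor, so a graph can be embedded one vertex at a time.

Later work went slightly below this density. Conlon, Ferber, Nenadov and \v{S}kori\'c \cite{CFNS} reached $p\gg n^{-1/(\Delta-1)}\log^5n$ for graphs on $(1-\varepsilon)n$ vertices and $\Delta\geq 3$. For spanning graphs, Ferber and Nenadov \cite{FN} reached
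$$p\geq\big(n^{-1}\log^3n\big)^{1/(\Delta-1/2)}.$$
These are the best general bounds known to us. For large $\Delta$, their exponents are about half of the one in \eqref{pstar}. The case $\Delta=2$ was solved by Ferber, Kronenberg and Luh \cite{FKL}, who conjectured that $p^*$ is the threshold for every $\Delta$.

The problem for a single graph is much better understood. Following the almost spanning result of Ferber, Luh and Nguyen \cite{FLN}, Frankston, Kahn, Narayanan and Park \cite{FKNP} proved that each given $H\in\HH(n,\Delta)$ appears w.h.p.\ once $p\gg p^*$. Universality does not follow by a union bound. For $\Delta\geq3$ there are $e^{\Theta(n\log n)}$ graphs to consider, whereas an isolated vertex already occurs with probability at least $(1-p)^{n-1}=e^{-o(n)}$.

\subsection{Percolation of words}

The same gap between ``each'' and ``all'' appears in percolation of words, introduced by Benjamini and Kesten \cite{BK}. There one asks whether all infinite binary sequences can be read along self-avoiding paths in a randomly labeled graph.

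Our starting point is the treatment of a two-dimensional long-range model by Gomes, Lima and Silva \cite{GLS2}, which builds on \cite{GLS1} and on the work of Nolin, Tassion and Teixeira \cite{NTT}. They divide the lattice into slices of geometrically growing size, and arrange that only a controlled number of letters matter in each slice. They then explore each slice repeatedly, always with fresh randomness, until the probability that all attempts fail is small enough for a union bound over the words relevant to that slice.

We carry this scheme over to graphs. The $\ell$-th slice deals with embedding problems on about $2^\ell$ vertices. Such a problem is described by $O(2^\ell\log n)$ bits, and the slice provides order $n/\log n$ fresh attempts at it.

\subsection{Results}

Our main result determines the exponent of the universality threshold for every $\Delta$.

\begin{theorem}\label{teo1}
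For every $\Delta\geq2$ there is $K=K(\Delta)$ such that, if
$$p\geq K\left(\frac{\log^5n}{n}\right)^{2/(\Delta+1)},$$
then w.h.p.\ $G(n,p)$ is universal for $\HH(n,\Delta)$.
\end{theorem}

Together with \eqref{pstar}, this shows that the threshold is $n^{-2/(\Delta+1)}$ up to a power of $\log n$. It improves the exponent of \cite{FN} for every $\Delta\geq3$. For $\Delta\geq4$ it also improves the exponent of \cite{CFNS} for almost spanning graphs. We do not obtain the exact power of the logarithm, so for $\Delta\geq3$ the following statement is not proved here.

\begin{conjecture}[Ferber, Kronenberg and Luh \cite{FKL}]
Theorem~\ref{teo1} holds with $\log^{1/\Delta}n$ in place of $\log^5n$.
\end{conjecture}

The method also applies to graphs that are sparser than their maximum degree suggests. Let $\HH(n,\Delta,s)$ consist of the graphs in $\HH(n,\Delta)$ that have an orientation with all out-degrees at most $s$. This includes all $s$-degenerate members of $\HH(n,\Delta)$ and, for $s=3$, all planar ones.

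\begin{theorem}\label{teo2}
For all integers $\Delta\geq2$ and $1\leq s\leq\Delta$ there is $K=K(\Delta)$ such that, if $p\geq K(n^{-1}\log^7n)^{1/(s+1)}$, then w.h.p.\ $G(n,p)$ is universal for $\HH(n,\Delta,s)$.
\end{theorem}

For $s$-degenerate graphs, the exponent obtained in \cite{FN} is $1/(2s)$. When $\Delta\geq2s$, disjoint copies of $K_{2s+1}$ s.how that the exponent in Theorem~\ref{teo2} cannot exceed $1/(s+\frac12)$.

In Section~\ref{sec_2} we construct the slices and the exploration, and deduce Theorem~\ref{teo1} from four lemmas. These lemmas are proved in Sections~\ref{sec_miss}, \ref{sec_light} and \ref{sec_lists}. Section~\ref{sec_gen} extends the argument to Theorem~\ref{teo2}.

\section{Proof of Theorem~\ref{teo1}}\label{sec_2}

\subsection{Proof overview}

We call the points of $[n]$ \textbf{sites}, and keep the word \textbf{vertex} for the graphs to be embedded. Sites are revealed one at a time. A new site completes a copy of a graph $F$ if it is adjacent to the right sites in a copy of $F-u$, for some vertex $u$. Any one copy of $F-u$ is unlikely to be completed, so we need many of them, and they must be well spread out.

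To obtain them we prove a stronger statement by induction. Each site carries random words, each vertex carries a \emph{key}, and a vertex may only be placed on a site whose word begins with its key. When $u$ is deleted, we append one letter to the key of each neighbor, from an alphabet of size $C\approx p^{-1/2}$. Different letters force different copies of $F-u$. In this way the two endpoints of an edge share its cost $1/p\approx C^2$ equally. Each key also starts with one extra letter, which keeps apart the copies obtained for different $u$. Keys therefore reach length $\Delta+1$, and they can be matched as long as $C^{\Delta+1}$ is somewhat smaller than $n$. This is the origin of the exponent $2/(\Delta+1)$.

The proof has four parts.

\medskip\noindent\textbf{Part I.} In Section~\ref{slices} we divide the sites into slices. Each slice has spare sites, and its own set of reserved vertices, called \emph{anchors}, which can fill whichever sites remain unused.

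\medskip\noindent\textbf{Part II.} In Section~\ref{exp_proc} we define the embedding problems, called \emph{tasks}, and an exploration of each slice. Starting from an unsolvable task, the exploration either produces an unsolvable task in the previous slice or meets many unlucky sites.

\medskip\noindent\textbf{Part III.} In Section~\ref{sec_final} we exclude the second outcome by a union bound in each slice.

\medskip\noindent\textbf{Part IV.} Sections~\ref{sec_miss}--\ref{sec_lists} supply the estimates. The main one bounds the probability that a site is unlucky.

\medskip
Besides the scheme of \cite{GLS2}, we borrow two ideas. Lemma~\ref{lists} is a variant of the robustly matchable bipartite graphs that Montgomery \cite{M} introduced for absorption. Spreading the edges at a vertex over the coordinates of a product is in the spirit of the explicit universal graphs of Alon and Capalbo \cite{AC}.

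\subsection{The slices}\label{slices}

Fix $\Delta\geq2$. The positive constants $\gamma,K_0,K_1,K_2$ below depend only on $\Delta$. A large constant $A=A(\Delta)$ is chosen in Section~\ref{sec_final}, and $n$ is always large in terms of $\Delta$ and $A$. Set
$$r=\lceil\log_2n\rceil+1,\qquad g=\left\lfloor\frac{n}{6\Delta^4r}\right\rfloor\geq\frac{n}{12\Delta^4\log n},\qquad q=\frac{12n\log n}{g}=O(\log^2n).$$
Let $k_0=0$ and, for $1\leq\ell\leq r$, let
$$k_\ell=\min\{2^{\ell-1},\,n-3gr\},\qquad m_\ell=k_\ell-k_{\ell-1}.$$
Thus $k_r=n-3gr$ and $k_{\ell-1}+1\geq k_\ell/2$.

Partition the sites into intervals $X_1,\dots,X_r,Y_1,\dots,Y_r$, in this order, with $|X_\ell|=m_\ell+g$ and $|Y_\ell|=2g$. We call $X_\ell$ the $\ell$-th \textbf{slice}. The graphs to be embedded will have vertex set $V_0\cup R$, where $|V_0|=k_r$ and $R=R_1\cup\dots\cup R_r$ with $|R_\ell|=3g$, all unions being disjoint. The elements of $R$ are the \textbf{anchors}.

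\begin{lemma}\label{lists}
There are lists $\Lambda(\alpha)\subset X_\ell\cup Y_\ell$, for $\alpha\in R_\ell$ and $1\leq\ell\leq r$, such that:
\begin{itemize}
\item[(i)] each list has at most $q$ sites, and each site is in at most $36\log n$ lists;
\item[(ii)] for each $\ell$ and each $U\subset X_\ell$ with $|U|=m_\ell$, there is a bijection
$$M_{\ell,U}:R_\ell\to(X_\ell\setminus U)\cup Y_\ell$$
with $M_{\ell,U}(\alpha)\in\Lambda(\alpha)$ for all $\alpha\in R_\ell$.
\end{itemize}
\end{lemma}

We fix such lists and bijections once and for all. They are deterministic.

We now introduce the randomness. Let
\begin{equation}\label{param}
B=\lceil A\log^2n\rceil,\quad C=\left\lfloor\Big(\frac{n}{AB\log^3n}\Big)^{1/(\Delta+1)}\right\rfloor,\quad \rho=\frac1{C^2},\quad \eta=\frac1{BC^{\Delta+1}}.
\end{equation}
Then
\begin{equation}\label{eta}
A\log^3n\leq n\eta\leq2A\log^3n.
\end{equation}
Each site $z$ carries the following data, all independent:
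\begin{itemize}
\item for each site $x\neq z$, an \textbf{arc} $z\to x$, present with probability $\rho$;
\item for each $v\in V_0$, a \textbf{word} $w_v(z)$, uniform in $[B]\times[C]^{\Delta+1}$.
\end{itemize}
Let $\F_z$ be the $\sigma$-field generated by the data of the sites $1,\dots,z$. Let $G$ be the graph in which two sites are adjacent if there is an arc between them in at least one direction. Then $G$ has the law of $G(n,2\rho-\rho^2)$, and $\rho=O((n^{-1}\log^5n)^{2/(\Delta+1)})$. By monotonicity in $p$, it suffices to prove that $G$ is w.h.p.\ universal for $\HH(n,\Delta)$.

\subsection{The exploration processes}\label{exp_proc}

\begin{definition}\label{task}
Let $1\leq\ell\leq r$. A \textbf{task of level $\ell$} is a quadruple $I=(F,\sigma,\psi,U)$ as follows.
\begin{itemize}
\item[T1.] $F$ is a graph of maximum degree at most $\Delta$ on $V\cup R$, where $V\subset V_0$ and $k_{\ell-1}\leq|V|\leq k_\ell$. No two anchors are adjacent, and each $v\in V$ is adjacent to at most one anchor. If there is such an anchor, we denote it by $\alpha(v)$, call $v$ \textbf{attached}, and put $e(v)=1$. Otherwise $e(v)=0$. We write $N(v)$ for the set of neighbors of $v$ in $V$, and $d(v)=|N(v)|$.
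\item[T2.] Each $v\in V$ has a \textbf{key} $\sigma_v\in[B]\times[C]^{\Delta+1-d(v)-2e(v)}$.
\item[T3.] Each attached $v$ with $\alpha(v)\in R_j$ for some $j>\ell$ has a prescribed site $\psi(v)\in\Lambda(\alpha(v))$.
\item[T4.] $U\subset X_\ell$ and $|U|=k_\ell-|V|$.
\end{itemize}
The \textbf{size} of $I$ is $|V|$. The task is \textbf{initial} if $U=\emptyset$.
\end{definition}

Since $d(v)+e(v)\leq\Delta$, the exponent in T2 is at least $1-e(v)$. In particular, the key of an unattached vertex has at least one letter from $[C]$. The set $U$ represents sites of the current slice that are already taken.

A \textbf{placement} for $I$ is an injection $\phi:V\to(X_1\cup\dots\cup X_\ell)\setminus U$ such that
$$U_j:=(\phi(V)\cup U)\cap X_j\quad\text{has exactly $m_j$ elements, for each }j\leq\ell.$$
A placement determines a \textbf{target} for each attached vertex $v$. If $\alpha(v)\in R_j$, the target is
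$$\phi^*(v)=\begin{cases}M_{j,U_j}(\alpha(v))&\text{if }j\leq\ell,\\ \psi(v)&\text{if }j>\ell.\end{cases}$$
In both cases $\phi^*(v)\in\Lambda(\alpha(v))$ and $\phi^*(v)\notin\phi(V)\cup U$. The placement is a \textbf{solution} if:
\begin{itemize}
\item[S1.] $\sigma_v$ is a prefix of $w_v(\phi(v))$, for every $v\in V$;
\item[S2.] $\phi(u)$ and $\phi(v)$ are adjacent in $G$ whenever $u,v\in V$ are adjacent in $F$;
\item[S3.] the arc $\phi(v)\to\phi^*(v)$ is present, for every attached $v$.
\end{itemize}
We say that $I$ is \textbf{solvable by $z$} if it has a solution with $\phi(V)\subset[z]$. This event belongs to $\F_z$, even though targets may be larger than $z$.

Suppose that $|V|>k_{\ell-1}$ and $z\in X_\ell\setminus U$. Given $u\in V$ and $\bfa=(a_v)\in[C]^{N(u)}$, form a new task of level $\ell$ by deleting $u$, appending $a_v$ to $\sigma_v$ for each $v\in N(u)$, and adding $z$ to $U$. These tasks are the \textbf{$z$-children} of $I$. If a placement for this child is extended by $u\mapsto z$, the result is a placement for $I$ with the same sets $U_j$. In particular, the targets of the other vertices do not change.

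Next we single out the tasks whose keys are well distributed. A site $x$ is \textbf{admissible} for $v\in V$ if $\sigma_v$ is a prefix of $w_v(x)$ and, in case $v$ is attached, $x$ has an arc to some site of $\Lambda(\alpha(v))$. For a set $S$ of sites, let $\load_I(S)$ be the number of $u\in V$ for which there is an injection $\iota:S\to N(u)$ with each $x\in S$ admissible for $\iota(x)$.

\begin{definition}\label{light}
Let $K_0=9\cdot2^\Delta\Delta^{\Delta+2}$. A task $I$ is \textbf{light up to $z$} if
\begin{equation}\label{eq_light}
\load_I(S)\leq K_0\big(n(BC)^{-|S|}+C\big)\quad\text{for all }S\subset[z]\text{ with }1\leq|S|\leq\Delta.
\end{equation}
It is \textbf{light} if it is light up to $n$.
\end{definition}

Being light up to $z$ is an event in $\F_z$. Loads depend on the task only through $F$ and $\sigma$, and they cannot increase when vertices are deleted or keys are lengthened. Hence the children of a light task are light.

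Let $I$ be an initial task of level $\ell$ that has no solution. We explore the sites of $X_\ell$ in \emph{decreasing} order, keeping a current task $J$, which is $I$ at the start. When site $z$ is reached, $J$ will not be solvable by $z$. We stop as soon as $J$ has size $k_{\ell-1}$. Until then, we do one of the following at $z$.
\begin{itemize}
\item[E1.] If some $z$-child of $J$ is not solvable by $z-1$, we replace $J$ by such a child. This is a \textbf{move}.
\item[E2.] Otherwise we keep $J$. This is a \textbf{miss}.
\end{itemize}
In either case the current task is now not solvable by $z-1$, as required. The exploration has two possible outcomes.

\medskip\noindent\emph{First outcome: $m_\ell$ moves are made.} The final task $J=(F,\sigma,\psi,U)$ has size $k_{\ell-1}$ and $|U|=m_\ell$. Its placements therefore avoid $X_\ell$, and so $J$ has no solution at all. This is impossible if $\ell=1$, since the empty map would be a solution. If $\ell\geq2$, extend $\psi$ by setting $\psi(v)=M_{\ell,U}(\alpha(v))$ whenever $\alpha(v)\in R_\ell$. Then $(F,\sigma,\psi,\emptyset)$ is an initial task of level $\ell-1$, with the same placements and targets as $J$. It has no solution, and it is light if $I$ is.

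\medskip\noindent\emph{Second outcome: the slice is exhausted after fewer than $m_\ell$ moves.} Then there are more than $g$ misses. Suppose that $I$ is light. At each miss, the current task $J$ has size at least $k_{\ell-1}+1\geq k_\ell/2$, and the following event occurs:
$$\M(J,z)=\left\{\begin{array}{c}J\text{ is light up to $z-1$, all $z$-children of $J$ are}\\ \text{solvable by $z-1$, and $J$ is not solvable by $z$}\end{array}\right\}\in\F_z.$$

To list the ways in which the second outcome can happen, define a \textbf{record of level $\ell$} to be an initial task of level $\ell$ followed by fewer than $m_\ell$ moves. Here a move is a site $z\in X_\ell$ together with a $z$-child of the preceding task, and the sites are decreasing. Records are deterministic objects.

\begin{lemma}\label{entropy}
There are at most $n^{K_1k_\ell}$ records of level $\ell$.
\end{lemma}

\begin{remark}
An exploration that begins with the whole graph in slice $r$ makes order $n\log n$ bits of choices, and this is far too many for a union bound in the small slices. Each slice has its own anchors for this reason. When slice $\ell$ is reached, the earlier choices matter only through the $k_\ell$ remaining vertices, with their edges, keys and prescribed sites.
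\end{remark}

\subsection{Proof conclusion}\label{sec_final}

We need two more lemmas. The first bounds the probability of a miss, given all smaller sites.

\begin{lemma}\label{miss}
Let $J=(F,\sigma,\psi,U)$ be a task of level $\ell$ and size $k>k_{\ell-1}$, and let $z\in X_\ell\setminus U$. Then
$$\P\big(\M(J,z)\,\big|\,\F_{z-1}\big)\leq\exp\left(-\frac{\gamma k\eta}{\log n}\right),$$
where $\gamma>0$ depends only on $\Delta$.
\end{lemma}

The second allows the exploration to start.

\begin{lemma}\label{start}
With high probability the following holds. For every $H\in\HH(n,\Delta)$ there is a light initial task of level $r$ whose graph is isomorphic to $H$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{teo1}]
Fix a record of level $\ell$. For each site $z\in X_\ell$ not used by its moves, let $J_z$ be the task reached after the moves at sites larger than $z$. There are more than $g$ such sites, and each $J_z$ is a deterministic task of size at least $k_\ell/2$. Say that the record \textbf{occurs} if $\M(J_z,z)$ holds for all these $z$.

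Reveal the sites in \emph{increasing} order. Since $\M(J_z,z)\in\F_z$, Lemma~\ref{miss} shows that the record occurs with probability at most
$$\exp\left(-\frac{\gamma gk_\ell\eta}{2\log n}\right)\leq\exp\left(-\frac{\gamma A}{24\Delta^4}\,k_\ell\log n\right),$$
where we used \eqref{eta} and the lower bound on $g$. Choose $A=24\Delta^4(K_1+1)/\gamma$. By Lemma~\ref{entropy}, the probability that some record of some level occurs is at most
\begin{equation}\label{final}
\sum_{\ell=1}^rn^{K_1k_\ell}\,n^{-(K_1+1)k_\ell}\leq\frac rn\longrightarrow0.
\end{equation}

Assume that no record occurs and that the conclusion of Lemma~\ref{start} holds. The exploration of a light initial task with no solution cannot have the second outcome. So there is no such task of level $1$, and such a task of level $\ell\geq2$ would produce one of level $\ell-1$. By induction, every light initial task has a solution.

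Let $H\in\HH(n,\Delta)$, and identify $H$ with the graph of the task given by Lemma~\ref{start}. Take a solution $\phi:V_0\to X_1\cup\dots\cup X_r$, and extend it to each $R_j$ by $M_{j,U_j}$. The extension is a bijection from $V_0\cup R$ to $[n]$. Edges inside $V_0$ are mapped to edges of $G$ by S2, and edges between $V_0$ and $R$ by S3. There are no edges inside $R$. Hence $G$ contains $H$.
\end{proof}

\section{Proof of Lemma~\ref{miss}}\label{sec_miss}

We use Janson's inequality \cite[Theorem 2.14]{JLR} in the following form. Consider finitely many independent indicator variables and a finite family of events $E_i$, each stating that all indicators in a set $Q_i$ equal $1$. Write $i\sim j$ if $Q_i\cap Q_j\neq\emptyset$, allowing $i=j$. If $\sum_{j\sim i}\P(E_j\mid E_i)\leq D$ for every $i$, then
\begin{equation}\label{janson}
\P(\text{no $E_i$ occurs})\leq\exp\Big(-\frac1{2D}\sum_i\P(E_i)\Big).
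\end{equation}

\begin{proof}[Proof of Lemma~\ref{miss}]
All probabilities in this proof are conditional on $\F_{z-1}$. We may assume that $J$ is light up to $z-1$ and that all its $z$-children are solvable by $z-1$, since otherwise $\M(J,z)$ does not occur.

For each child $(u,\bfa)$, take its lexicographically first solution with image in $[z-1]$. Extend this solution by $u\mapsto z$ to a placement $\phi_{u,\bfa}$ for $J$. Let $T_{u,\bfa}$ consist of the sites of $\phi_{u,\bfa}(N(u))$ and, if $u$ is attached, the target $\phi_{u,\bfa}^*(u)$. This set is determined by $\F_{z-1}$. It has exactly $d(u)+e(u)\leq\Delta$ elements and does not contain $z$. Define
$$E_{u,\bfa}=\{\sigma_u\text{ is a prefix of }w_u(z)\}\cap\{z\to x\text{ for all }x\in T_{u,\bfa}\}.$$
If $E_{u,\bfa}$ occurs, then $\phi_{u,\bfa}$ is a solution and $J$ is solvable by $z$.

These events are of the type covered by \eqref{janson}, with one indicator for the key of each $u\in V$ and one for each arc leaving $z$. By T2 and \eqref{param},
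\begin{equation}\label{mean}
\P(E_{u,\bfa})=B^{-1}C^{-(\Delta+1-d(u)-2e(u))}\,C^{-2(d(u)+e(u))}=\eta\,C^{-d(u)}.
\end{equation}
There are $C^{d(u)}$ choices of $\bfa$ for each $u$, so the probabilities add up to $k\eta$. It remains to show that we can take $D=K_2\log n$. The lemma then follows with $\gamma=1/(2K_2)$.

Fix $(u,\bfa)$, and write $E=E_{u,\bfa}$ and $T=T_{u,\bfa}$. The \textbf{trace} of a pair $(u',\bfa')$ is $(S,\iota)$, where
$$S=T\cap\phi_{u',\bfa'}(N(u'))$$
and $\iota:S\to N(u')$ sends each site to the vertex placed on it. Note that $S\subset[z-1]$ and that each $x\in S$ is admissible for $\iota(x)$ in $J$. For a given $u'$ there are at most $2^\Delta$ choices of $S$, and at most $\Delta^\Delta$ choices of $\iota$ for each $S$.

If $v=\iota(x)$, then S1 for the child forces $a'_v$ to be the letter of $w_v(x)$ that follows the prefix $\sigma_v$. Consequently,
\begin{equation}\label{count}
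\text{at most $C^{d(u')-|S|}$ vectors $\bfa'$ have a given trace $(S,\iota)$.}
\end{equation}

Call $u'$ \textbf{exceptional} if $u'=u$, or if $u'$ is attached and $\Lambda(\alpha(u'))$ meets $T$. We treat the two kinds of vertices separately.

\medskip\noindent\emph{Exceptional vertices.} By Lemma~\ref{lists}(i), at most $36\Delta\log n$ lists meet $T$. Each anchor has at most $\Delta$ neighbors, so there are at most $1+36\Delta^2\log n$ exceptional vertices. The event $E_{u',\bfa'}$ requires $d(u')-|S|$ arcs to sites outside $T$, and hence
$$\P(E_{u',\bfa'}\mid E)\leq\rho^{d(u')-|S|}.$$
By \eqref{count} and $C\rho\leq1$, each trace contributes at most $1$. The exceptional vertices thus contribute at most
\begin{equation}\label{exceptional}
(2\Delta)^\Delta\big(1+36\Delta^2\log n\big).
\end{equation}

\noindent\emph{Other vertices.} Now $u'\neq u$ and $T_{u',\bfa'}\cap T=S$. The two events share an indicator only if $S\neq\emptyset$, and by \eqref{mean},
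$$\P(E_{u',\bfa'}\mid E)=\eta\,C^{-d(u')}\rho^{-|S|}.$$
By \eqref{count}, each trace contributes at most $\eta C^{|S|}$. A given nonempty set $S$ appears in the traces of at most $\load_J(S)$ vertices $u'$. Using \eqref{eq_light}, the total contribution is at most
\begin{equation}\label{ordinary}
\Delta^\Delta\sum_{\substack{S\subset T\cap[z-1]\\ S\neq\emptyset}}\eta\,C^{|S|}\load_J(S)\leq(2\Delta)^\Delta K_0\Big(\frac{n\eta}B+\eta C^{\Delta+1}\Big).
\end{equation}
By \eqref{param} and \eqref{eta}, the last bracket is at most $2\log n+1$, whatever the value of $A$.

\medskip
The sum of \eqref{exceptional} and \eqref{ordinary} is at most $K_2\log n$, with $K_2$ depending only on $\Delta$.
\end{proof}

\section{Proof of Lemma~\ref{start}}\label{sec_light}

We first record a standard tail bound. Let $Z$ be a sum of indicator variables that can be divided into $\chi$ classes, with the variables in each class mutually independent. Suppose that $\mathbb{E}Z\leq\mu$. H\"older's inequality gives $\mathbb{E}\exp(Z/\chi)\leq\exp(2\mu/\chi)$, and therefore
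\begin{equation}\label{tail}
\P(Z\geq3\mu)\leq\exp(-\mu/\chi).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{start}]
We begin with an event that does not involve $H$. For a set $S$ of sites with $1\leq|S|\leq\Delta$, let $Z(S)$ be the number of anchors $\alpha$ such that every $x\in S$ has an arc into $\Lambda(\alpha)$. Since $q\rho\leq1/C$, we have
$$\mathbb{E}Z(S)\leq n(q\rho)^{|S|}\leq nC^{-|S|}.$$
Anchors with pairwise disjoint lists give independent indicators. By Lemma~\ref{lists}(i) and greedy coloring, \eqref{tail} applies with $\chi\leq36q\log n+1$. As $C$ is at least a fixed positive power of $n$, a union bound shows that w.h.p.
\begin{equation}\label{regular}
Z(S)\leq3\big(nC^{-|S|}+C\big)\quad\text{for all $S$ with }1\leq|S|\leq\Delta.
\end{equation}
From now on, fix any outcome of the arcs and words that satisfies \eqref{regular}.

Let $H\in\HH(n,\Delta)$. A ball of radius $4$ in $H$ has at most $2\Delta^4$ vertices, and $3gr\leq n/(2\Delta^4)$. We can therefore greedily choose $3gr$ vertices at mutual distance at least $5$. Identify them with $R$, and identify the other vertices with $V_0$. Then $H$ satisfies T1, and every vertex is within distance $2$ of at most one anchor.

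Choose the keys $\sigma_v$ independently and uniformly, subject to T2. Condition T3 is empty at level $r$, so with $U=\emptyset$ we obtain an initial task $I$. We show that $I$ is light with positive probability over the choice of keys.

Fix $S$ with $1\leq|S|\leq\Delta$. Suppose that $u$ is counted in $\load_I(S)$ through an injection $\iota$, and let $S_1$ be the set of $x\in S$ for which $\iota(x)$ is attached. If $S_1\neq\emptyset$, all the vertices of $\iota(S_1)$ are attached to the same anchor, and this anchor is counted in $Z(S_1)$. Moreover, $u$ is a neighbor of a neighbor of that anchor. Thus, for given $S_1$, the vertex $u$ lies in a set that does not depend on the keys and has size at most
$$3\Delta^2\big(nC^{-|S_1|}+C\big).$$
This bound also holds, trivially, when $S_1=\emptyset$.

Given $u$ and $\iota$, the key of $\iota(x)$ is a prefix of $w_{\iota(x)}(x)$ with probability at most $1/B$ if $x\in S_1$, and at most $1/(BC)$ otherwise. These events are independent over $x\in S$. Summing over $S_1$, $u$ and $\iota$, we get
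\begin{align*}
\mathbb{E}\load_I(S)&\leq\sum_{S_1\subset S}3\Delta^{\Delta+2}\big(nC^{-|S_1|}+C\big)B^{-|S|}C^{-|S\setminus S_1|}\\
&\leq\frac{K_0}3\big(n(BC)^{-|S|}+C\big).
\end{align*}

Whether $u$ is counted depends only on the keys of its neighbors. Fewer than $\Delta^2$ other vertices share a neighbor with $u$, so \eqref{tail} applies with $\chi=\Delta^2$. Hence \eqref{eq_light} fails for $S$ with probability at most $\exp(-C/\Delta^2)$. There are at most $\Delta n^\Delta$ sets $S$, so some choice of keys makes $I$ light.
\end{proof}

\section{Proofs of Lemmas~\ref{lists} and \ref{entropy}}\label{sec_lists}

\begin{proof}[Proof of Lemma~\ref{lists}]
For each $\ell$, join every anchor of $R_\ell$ to every site of $X_\ell\cup Y_\ell$ independently with probability $\beta=4\log n/g$. Let $\Lambda(\alpha)$ be the neighborhood of $\alpha$. The expected degree of a site is $12\log n$, and that of an anchor is at most $q/3$. By \eqref{tail} with $\chi=1$, property (i) holds w.h.p.

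We claim that w.h.p., for every $\ell$:
\begin{itemize}
\item[(a)] any $j\leq2g$ sites of $X_\ell\cup Y_\ell$ together have at least $j$ neighbors;
\item[(b)] any $j\leq g$ anchors of $R_\ell$ together have at least $j$ neighbors in $Y_\ell$.
\end{itemize}
A violation of either statement is specified by a set of size $j$ and a set of size $j-1$ containing the relevant neighbors. It forces at least $jg$ given edges to be absent. The probability of a violation is therefore at most
$$2r\sum_{j\geq1}n^{2j}\exp(-\beta jg)=2r\sum_{j\geq1}n^{-2j}=o(1).$$

Fix an outcome satisfying (i), (a) and (b). Given $U$, let $W=(X_\ell\setminus U)\cup Y_\ell$, so that $|W|=3g=|R_\ell|$. Suppose that some $W'\subset W$ has fewer than $|W'|$ neighbors. By (a), $|W'|>2g$, so $j=3g-|W'|+1$ is at most $g$. There are $j$ anchors of $R_\ell$ with no neighbor in $W'$. Their neighbors in $Y_\ell$ all lie in $W\setminus W'$, which has $j-1$ elements. This contradicts (b), and Hall's theorem gives (ii).
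\end{proof}

\begin{proof}[Proof of Lemma~\ref{entropy}]
An initial task of level $\ell$ is determined by listing its $k_\ell$ vertices in $V$ with their neighbors, keys and prescribed sites. For each vertex there are at most $n$ choices of name, $n^\Delta$ choices of neighbors, $1/\eta\leq n$ choices of key, and $n$ choices of prescribed site. This gives at most $n^{(\Delta+3)k_\ell}$ initial tasks.

A move is determined by a site, a vertex, and at most $\Delta$ letters from $[C]$, so it has at most $n^{\Delta+2}$ possibilities. There are thus at most $n^{(\Delta+2)m_\ell}$ sequences of fewer than $m_\ell$ moves. Since $m_\ell\leq k_\ell$, we may take $K_1=2\Delta+5$.
\end{proof}

\section{Generalization}\label{sec_gen}

In the proof of Theorem~\ref{teo1}, the two endpoints of an edge share its cost equally. For Theorem~\ref{teo2} we charge each edge entirely to its tail.

\begin{proof}[Proof of Theorem~\ref{teo2}]
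Keep the slices, anchors and lists. Replace \eqref{param} by
$$B=\lceil Aq\log^2n\rceil,\quad C=\left\lfloor\Big(\frac{n}{AB\log^3n}\Big)^{1/(s+1)}\right\rfloor,\quad\rho=\frac1C,\quad\eta=\frac1{BC^{s+1}},$$
and take the words uniform in $[B]\times[C]^{s+1}$. Then \eqref{eta} still holds, and $\rho=O((n^{-1}\log^7n)^{1/(s+1)})$. We make three changes to the definitions.
\begin{itemize}
\item A task now includes an orientation of the edges inside $V$, with out-degrees $d^+(v)\leq s$ and in-degrees $d^-(v)$. The key of $v$ lies in $[B]\times[C]^{s+1-d^+(v)-e(v)}$. As before, an unattached vertex has at least one letter from $[C]$.
\item When $u$ is deleted to form a child, a letter is appended only to the keys of its in-neighbors. These are the vertices whose out-degree drops.
\item In \eqref{eq_light}, the term $n(BC)^{-|S|}$ is replaced by $n(q/(BC))^{|S|}$.
\end{itemize}
Placements and solutions ignore the orientation, and the exploration is unchanged. It remains to check Lemmas~\ref{entropy}, \ref{start} and \ref{miss}.

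The orientation adds at most $2^\Delta\leq n$ choices per vertex, so Lemma~\ref{entropy} holds with $K_1=2\Delta+6$.

In the proof of Lemma~\ref{start}, the value of $\rho$ was used only through $q\rho\leq1/C$. Now $q\rho=q/C$, so \eqref{regular} holds with $n(q/C)^{|S|}$ in place of $nC^{-|S|}$. The computation that follows it then gives the modified form of \eqref{eq_light}, for every $H\in\HH(n,\Delta,s)$.

In the proof of Lemma~\ref{miss}, each $u$ has $C^{d^-(u)}$ children, and \eqref{mean} becomes
$$\P(E_{u,\bfa})=B^{-1}C^{-(s+1-d^+(u)-e(u))}\,C^{-(d^+(u)+d^-(u)+e(u))}=\eta\,C^{-d^-(u)}.$$
The probabilities again add up to $k\eta$. Given a trace $(S,\iota)$ of $u'$, let $j$ be the number of out-neighbors of $u'$ in $\iota(S)$, so that $j\leq\min\{|S|,d^+(u')\}\leq s$. The bound \eqref{count} becomes $C^{d^-(u')-|S|+j}$, which is at most $C^{d(u')-|S|}$. Since $C\rho=1$, the bound \eqref{exceptional} is unchanged. If $u'$ is not exceptional, a trace with $S\neq\emptyset$ contributes at most
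$$C^{d^-(u')-|S|+j}\cdot\eta\,C^{-d^-(u')}\rho^{-|S|}=\eta\,C^j\leq\eta\,C^{\min\{|S|,s\}}.$$
As $q\leq B$, the bracket on the right of \eqref{ordinary} becomes
$$\frac{n\eta q}B+\eta C^{s+1}\leq2\log n+1.$$
Thus Lemma~\ref{miss} holds with $\gamma$ depending only on $\Delta$. The argument of Section~\ref{sec_final} now applies without change.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} N. Alon and M. Capalbo, Sparse universal graphs for bounded-degree graphs, \emph{Random Structures Algorithms} 31 (2007).

\bibitem{ACKRRS} N. Alon, M. Capalbo, Y. Kohayakawa, V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, Universality and tolerance, \emph{Proc. 41st IEEE FOCS} (2000).

\bibitem{BK} I. Benjamini and H. Kesten, Percolation of arbitrary words in $\{0,1\}^{\mathbb N}$, \emph{Ann. Probab.} 23 (1995).

\bibitem{CFNS} D. Conlon, A. Ferber, R. Nenadov and N. \v{S}kori\'c, Almost-spanning universality in random graphs, \emph{Random Structures Algorithms} 50 (2017).

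\bibitem{DKRR} D. Dellamonica Jr., Y. Kohayakawa, V. R\"odl and A. Ruci\'nski, An improved upper bound on the density of universal random graphs, \emph{Random Structures Algorithms} 46 (2015).

\bibitem{FKL} A. Ferber, G. Kronenberg and K. Luh, Optimal threshold for a random graph to be 2-universal, \emph{Trans. Amer. Math. Soc.} 372 (2019).

\bibitem{FLN} A. Ferber, K. Luh and O. Nguyen, Embedding large graphs into a random graph, \emph{Bull. London Math. Soc.} 49 (2017).

\bibitem{FN} A. Ferber and R. Nenadov, Spanning universality in random graphs, \emph{Random Structures Algorithms} 53 (2018).

\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021).

\bibitem{GLS1} P. A. Gomes, O. Lima and R. W. C. Silva, Percolation of words on the hypercubic lattice with one-dimensional long-range interactions, \emph{Stochastic Process. Appl.} 153 (2022).

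\bibitem{GLS2} P. A. Gomes, O. Lima and R. W. C. Silva, Truncated long-range percolation of words on the square lattice, arXiv:2412.19379.

\bibitem{JLR} S. Janson, T. {\L}uczak and A. Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.

\bibitem{JKV} A. Johansson, J. Kahn and V. Vu, Factors in random graphs, \emph{Random Structures Algorithms} 33 (2008).

\bibitem{M} R. Montgomery, Spanning trees in random graphs, \emph{Adv. Math.} 356 (2019).

\bibitem{NTT} P. Nolin, V. Tassion and A. Teixeira, No exceptional words for Bernoulli percolation, \emph{J. Eur. Math. Soc.} 25 (2023).

\end{thebibliography}

\end{document}
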